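\documentclass{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,enumerate,hyperref}

\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem*{question}{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\OO}{\mathbb O}
\newcommand{\Sph}{\mathbb S}
\newcommand{\cP}{\mathcal P}
\newcommand{\cD}{\mathcal D}
\newcommand{\fF}{\mathfrak F}
\newcommand{\fS}{\mathfrak S}
\newcommand{\Hb}{H_{\mathrm b}}
\newcommand{\Hcb}{H_{\mathrm{cb}}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Fl}{\mathrm{Fl}}
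\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\sr}{\mathrm{sr}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\sgn}{\mathrm{sgn}}
\newcommand{\cone}{\mathrm{cone}}

\title[Stability ranges in bounded cohomology]{Improved and optimal stability ranges for the bounded cohomology of general linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Kastenholz and Sroka proved that the bounded cohomology of $\GL_n(R)$ stabilizes with slope $1/2$ whenever $R$ has finite stable rank. We obtain slope $1$ for all of these rings, slope $3/2$ for all fields, and slope $2$ for number fields and their rings of $S$-integers. In the last case the slope is optimal, and the same optimal range holds for the continuous bounded cohomology of $\GL_n(\R)$ and $\GL_n(\C)$. The main new ingredient is that the continuous bounded cohomology of $\SL_n(\R)$ and $\SL_n(\C)$ is finite-dimensional in every degree.
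\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The bounded cohomology $\Hb^q(\Gamma)$ of a group $\Gamma$ is defined by real cochains that are bounded as functions. It has been a tool in geometry since Gromov's work \cite{Gro}, but it has rarely been computed beyond the first few degrees. Stability theorems reduce such computations, in each degree, from an infinite family of groups to finitely many members. We study the restriction maps
\[
\rho^q_n\colon \Hb^q(\GL_{n+1}(R))\longrightarrow \Hb^q(\GL_n(R)),\qquad n\ge1,
\]
for a unital ring $R$. One speaks of stability with \emph{slope} $\lambda$ if there is a constant $c$ such that $\rho_n^q$ is bijective for $q\le\lambda n+c$.

Let $\sr(R)$ be the Bass stable rank. Kastenholz--Sroka \cite[\S1.2]{KS} proved that $\rho^q_n$ is bijective for $q\le(n-\sr(R))/2$ and injective in one further degree. This article has two aims: to raise the slope for the same class of rings, and to find the optimal slope for the rings of arithmetic interest.

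\subsection{Stability ranges for linear groups}

Our first result doubles the range of \cite{KS} under the same hypothesis.

\begin{mainthm}\label{A}
Let $R$ be a unital ring of finite stable rank. Then $\rho_n^q$ is bijective for $q\le n-\sr(R)$ and injective for $q\le n-\sr(R)+1$.
\end{mainthm}

Over fields the range can be tripled.

\begin{mainthm}\label{B}
Let $R$ be a field. Then $\rho^q_n$ is bijective for $q\le 3n/2$ and injective for $q\le 3n/2+1$.
\end{mainthm}

The main result concerns a number field $K$. Below, $S$ is a finite set of places of $K$ containing the archimedean ones, and $\mathcal O_S$ is the ring of $S$-integers.

\begin{mainthm}\label{C}
Let $R=K$ or $R=\mathcal O_S$.
\begin{enumerate}[(i)]
\item If $R=K$ or $|S|\ge2$, then $\rho_n^q$ is bijective for $q\le 2n-1$ and injective for $q\le 2n$.
\item If $|S|=1$, for instance if $R=\Z$, then $\rho_n^q$ is bijective for $q\le 2n-3$ and injective for $q\le 2n-1$.
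\item The map $\rho_n^{2n+1}$ is not injective if $n$ is even. If $K$ has a complex place, it is not injective for any $n$.
\end{enumerate}
\end{mainthm}

Thus the optimal slope for each of these rings is $2$, and the range of injectivity in (i) is sharp.

\subsection{Continuous bounded cohomology and previous works}

Stability for the continuous bounded cohomology $\Hcb^*$ of general linear groups is due to Monod \cite{Mon04}. The range recorded by De la Cruz Mengual--Hartnick \cite[Example 1.4]{DH} is $q\le n/2+1$. To our knowledge no slope above $1/2$ was known for $\GL_n(\R)$, $\GL_n(\C)$ or $\GL_n(\Z)$. The cases $K=\Q$ and $K=\Q(i)$ of Theorem~\ref{C} give the following.

\begin{maincor}\label{D}
For $k=\R$ or $\C$, the restriction $\Hcb^q(\GL_{n+1}(k))\to\Hcb^q(\GL_n(k))$ is bijective for $q\le2n-1$ and injective for $q\le 2n$. It is not injective for $q=2n+1$ if $k=\C$ or $n$ is even.
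\end{maincor}

The proof of Theorem~\ref{C} depends on a finiteness theorem. Write $K_\infty=K\otimes_\Q\R$.

\begin{mainthm}\label{E}
The spaces $\Hcb^q(\SL_n(K_\infty))\cong\Hb^q(\SL_n(K))$ are finite-dimensional for all $n$ and $q$. In particular, so are $\Hcb^q(\SL_n(\R))$ and $\Hcb^q(\SL_n(\C))$.
\end{mainthm}

As far as we know, this was available only in low degrees. See \cite{Mon24} for a survey, \cite{BS,Bla,GCQ} for recent work in degree four, and \cite[\S1.2]{CRH} for the question of finite-dimensionality.

\subsection{Methods and their origin}

Theorem~\ref{A} combines the uniform acyclicity theorem of \cite{KS} with the fact that permutation matrices annihilate the higher columns of an alternating spectral sequence. In ordinary homology this idea appears in work of Nesterenko--Suslin \cite{NS} and Bernard--Miller--Sroka \cite{BMS}.

For Theorem~\ref{B} we carry part of the theory of Galatius--Kupers--Randal-Williams \cite{GKRW1,GKRW2} over to $\ell^1$-homology. They identified the double bar construction of the general linear groups with homology in the tensor square of the Steinberg module, and they computed the coinvariants of that module. The generators we use are the Coxeter pairs of Charlton--Radchenko--Rudenko \cite{CRR}. The same formalism lets us compare $\ell^1$-homology with ordinary homology over a number field. Ordinary homology stabilizes there with slope $2$ by the theorem of Borel--Yang \cite{BY}, a fact also exploited by Kupers--Rudenko--Sierra \cite{KRS}. The comparison requires Theorem~\ref{E}.

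To prove Theorem~\ref{E} we regard an ultrapower of $\R$ or $\C$ as a valued field. Over it we use the flatmate complex of Bucher--Monod \cite{BM} and Monod \cite{Mon24}, who introduced it for non-archimedean local fields. Our way of extracting uniform bounds is related to the support control of \cite{Mon24}.

The classes in Theorem~\ref{C}(iii) are bounded versions of Borel classes, which we obtain from an integral cocycle of Goncharov \cite{Gon}. Kupers--Rudenko--Sierra \cite[\S1.2]{KRS} have announced a proof of Monod's surjectivity conjecture, which includes the boundedness of these classes. We claim no priority for that statement and do not use their announcement.

\subsection{Limitations and outlook}

We do not determine the optimal slope for all rings. Our results place the best slope valid for all rings of finite stable rank in $[1,2]$, and the best slope valid for all fields in $[3/2,2]$. We also do not treat the automorphism groups of quadratic modules considered in \cite{KS}.

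\begin{question}
Does slope $2$ hold for every field, or even for every ring of finite stable rank?
\end{question}

\subsection{Outline}

Section~\ref{s:l1} recalls $\ell^1$-homology. Theorems~\ref{A} and~\ref{B} are proved in Sections~\ref{s:one} and~\ref{s:fields}. Section~\ref{s:flat} establishes the uniform acyclicity of flatmate complexes over valued fields, and Section~\ref{s:finite} proves Theorem~\ref{E}. Section~\ref{s:two} contains the proofs of Theorem~\ref{C} and Corollary~\ref{D}.

\section{Preliminaries on \texorpdfstring{$\ell^1$}{l1}-homology}\label{s:l1}

In this section we collect the homological algebra used later. Chain complexes are real and bounded below, and homology is formed without taking closures. A complex is \emph{$k$-connective} if its homology vanishes in degrees less than $k$. The shift $C[k]$ raises degrees by $k$.

Let $\cP$ be the category of Banach spaces isomorphic to a complemented subspace of some $\ell^1(X)$, with bounded maps and the completed projective tensor product. A bounded surjection from a Banach space onto an object of $\cP$ splits.

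\begin{lemma}\label{l:proj}
Let $C$ be a complex in $\cP$.
\begin{enumerate}[(i)]
\item If $C$ is $k$-connective, it is homotopy equivalent in $\cP$ to a complex concentrated in degrees $\ge k$. If $C$ is acyclic, it is contractible. Hence quasi-isomorphisms are homotopy equivalences, and connectivities add under tensor products.
\item If the dual of $C$ has finite-dimensional cohomology in each degree, then $C$ is homotopy equivalent to its homology, which is dual to that cohomology. In particular, a chain map is a quasi-isomorphism if its dual is one.
\end{enumerate}
\end{lemma}

\begin{proof}
If the lowest homology group vanishes, the lowest differential is onto and splits. Remove the resulting contractible summand and repeat; this gives (i). In (ii), the dual differentials have closed range, since their ranges have finite codimension in the cocycles. By the closed range theorem the differentials of $C$ have closed range, and homology is dual to cohomology. The boundaries are then complemented in the cycles, and one splits $C$ from the bottom as before.
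\end{proof}

A complex with a basis in each degree is \emph{uniformly $k$-acyclic} if, for $j\le k$, every $j$-cycle $z$ bounds a chain of $\ell^1$-norm at most $c_j\|z\|$; compare \cite{MM,KS}. Differentials are assumed bounded.

\begin{lemma}\label{l:ubc}
The $\ell^1$-completion of a uniformly $k$-acyclic complex is $(k+1)$-connective. Its $(k+1)$-cycles form a complemented subspace in which the finite cycles are dense.
\end{lemma}

\begin{proof}
Define a bounded contraction $h$ in degrees $\le k$ inductively, by filling $x-h\partial x$ for each basis element $x$. It extends to the completion, and $1-h\partial$ projects onto the $(k+1)$-cycles.
\end{proof}

For a Banach $G$-module $E$, let $C(G;E)$ be the $\ell^1$-completed normalized bar complex and $H_*^{\ell^1}(G;E)$ its homology. The functor $C(G;-)$ is exact, and the dual of $C(G)=C(G;\R)$ computes $\Hb^*(G)$. The usual formulas for Shapiro's lemma, the Eilenberg--Zilber theorem, normalization and the triviality of inner automorphisms are bounded, so these results hold for completed chains. A surjection of groups with amenable kernel induces an isomorphism in bounded cohomology with dual coefficients \cite[Chapter 4]{Fri}. By Lemma~\ref{l:proj} it does so in $\ell^1$-homology with trivial or sign coefficients.

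Write $G_n=\GL_n(R)$. By Lemma~\ref{l:proj}(i) and the long exact sequence:
\begin{equation}\label{e:cone}
\parbox{0.8\textwidth}{if $\cone\bigl(C(G_n)\to C(G_{n+1})\bigr)$ is $(k+1)$-connective, then $\rho_n^q$ is injective for $q\le k$ and bijective for $q\le k-1$.}
\end{equation}

\section{Slope one for rings of finite stable rank}\label{s:one}

Let $s=\sr(R)$ and $m\ge s+1$. Let $X_p$ be the set of split injections $R^{p+1}\to R^m$. We use two results of Kastenholz--Sroka \cite[\S4.2 and \S9.2]{KS}: the augmented chain complex of $X_\bullet$ is uniformly $(m-s-1)$-acyclic, and $G_m$ acts transitively on $X_p$ for $p\le m-s-1$.

\begin{proof}[Proof of Theorem~\ref{A}]
The symmetric group $\fS_{p+1}$ acts on $X_p$. Alternation is an idempotent $G_m$-equivariant chain map of the augmented complex $\ell^1(X_\bullet)$. Its image $D$, with $D_{-1}=\R$, is $(m-s)$-connective by Lemma~\ref{l:ubc}. So is the total complex of $C(G_m;D)$.

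For $0\le p\le m-s-1$, the stabilizer of $x=(e_1,\dots,e_{p+1})$ is an extension of $G_{m-p-1}$ by an abelian group. Hence the map $C(G_{m-p-1})\to C(G_m;\ell^1(X_p))$ defined by $x$ is a quasi-isomorphism. Suppose $p\ge1$. A transposition in $\fS_{p+1}$ sends $x$ to $wx$, where $w$ is a permutation matrix centralizing $G_{m-p-1}$. It therefore acts as the identity on $H_*^{\ell^1}(G_m;\ell^1(X_p))$, and the summand $C(G_m;D_p)$ is acyclic.

For any $p\ge1$, a transposition of a sequence in $X_p$ is realized by an automorphism of $R^m$ fixing a complement. It thus acts trivially on $H_0^{\ell^1}(G_m;\ell^1(X_p))=\ell^1(X_p/G_m)$, so $H_0^{\ell^1}(G_m;D_p)=0$.

The quotient of the total complex by its columns $p=-1,0$ is therefore $(m-s+1)$-connective. So these two columns form an $(m-s)$-connective complex. That complex is equivalent to $\cone(C(G_{m-1})\to C(G_m))[-1]$. Apply \eqref{e:cone} with $m=n+1$. For $n<s$ the theorem is trivial.
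\end{proof}

\section{Steinberg modules and slope \texorpdfstring{$3/2$}{3/2} for fields}\label{s:fields}

Throughout this section $F$ is a field and $G_n=\GL_n(F)$. We assemble the chains of the groups $G_n$ into a commutative algebra and estimate the degrees of its generators.

\subsection{Bounded generation}

Let $\fF$ be the pointed simplicial set whose $p$-simplices are a base point and the chains of subspaces $0=E_0\subseteq\dots\subseteq E_p=F^n$. The face $d_i$ omits $E_i$, and gives the base point if the result does not run from $0$ to $F^n$. The normalized reduced chains of $\fF$ are the augmented chains of the Tits building, shifted by $2$. They are uniformly $(n-1)$-acyclic \cite[\S8]{KS}, and their $n$-cycles form the Steinberg module $\St$.

A basis $v_1,\dots,v_n$ defines an apartment class $[v_1,\dots,v_n]\in\St$; we set this symbol equal to zero for dependent vectors. The following facts are classical \cite{Sol,LS}.
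\begin{enumerate}[(a)]
\item The symbols are alternating, and $\sum_i(-1)^i[v_0,\dots,\widehat{v_i},\dots,v_n]=0$ for non-zero vectors $v_i$.
\item The apartments containing a given complete flag form a basis of $\St$. Up to sign, the coordinates of a cycle are its coefficients on the opposite flags.
\end{enumerate}
Give $W=\St\otimes\St$ the $\ell^1$-norm on pairs of flags, and let $\widehat W$ be its completion. For $J\subseteq\{1,\dots,n-1\}$ put $u_i=e_i-e_{i+1}$ if $i\in J$ and $u_i=e_i$ otherwise, and define
\[
w_J=[e_1,\dots,e_n]\otimes[u_1,\dots,u_n].
\]

\begin{lemma}\label{l:gen}
Every $w\in W$ is a sum $\sum_i a_ig_iw_{J_i}$ with $g_i\in G_n$ and $\sum|a_i|\le c_n\|w\|$. In the coinvariants $W_{G_n}$, each $w_J$ is a multiple of $w_\emptyset$.
\end{lemma}

\begin{proof}
We prove the first claim by induction, with all $g_i$ fixing $e_1$. The case $n=1$ is clear. Each reduction below changes the sum of the absolute values of the coefficients by a factor depending only on $n$.

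By (b) we may assume that $w$ is a product of two apartments, the first of the form $[e_1,x]$. After translating, $x$ is a basis of $E=\langle e_2,\dots,e_n\rangle$. By (b) for a flag containing $E$, we may assume that the second apartment is $[e_1-v,y]$, with $v\in E$ and $y$ a basis of $E$. Acting by $\GL(E)$, we arrange that $v\in\{0,e_2\}$. The linear map $[x]\otimes[y]\mapsto[e_1,x]\otimes[e_1-v,y]$ is equivariant for the stabilizer of $e_2$ in $\GL(E)$. Now apply the induction hypothesis to $[x]\otimes[y]$.

The set $J$ divides $\{1,\dots,n\}$ into intervals, and $e_i$ is the sum of the $u_j$ with $j\ge i$ in the interval of $i$. Let $Y$ be the group of linear maps that permute the $u_j$ within each interval. By (a), an apartment equals its barycentric subdivision, with sums of vectors as barycentres. Subdividing each interval gives $[u]=\sum_{\pi\in Y}\sgn(\pi)\,\pi[e]$. Since $\pi[u]=\sgn(\pi)[u]$, we obtain $[u]\otimes[u]=\sum_{\pi\in Y}\pi w_J$. The left side is a translate of $w_\emptyset$.
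\end{proof}

\subsection{The double bar construction}

We work either in $\cP$ or in the category of real vector spaces. An \emph{algebra} is a sequence $A=(A_n)_{n\ge0}$ of non-negatively graded complexes, with $A_0=\R$ and unital, associative, graded-commutative products $A_a\otimes A_b\to A_{a+b}$. We call $n$ the \emph{weight}.

For a finite pointed set $Q$, let $A^{\otimes Q}$ have one tensor factor for each element other than the base point. Pointed maps act by multiplying factors; a factor sent to the base point is projected to $A_0$.

\begin{definition}
Let $\Sph=S^1\wedge S^1$, where $S^1_p=\{*,1,\dots,p\}$ is the simplicial circle. We write $T(A)$ for the total complex of $p\mapsto A^{\otimes\Sph_p}$. It is graded by weight.
\end{definition}

Fix a character $\chi\colon F^\times\to\{\pm1\}$ with $\chi(-1)=1$. A subscript $\chi$ twists a $G_n$-module by $\chi\circ\det$. Let $\fS_n$ act by conjugation with permutation matrices, and put
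\[
A_n=C(G_n;\R_\chi)_{\fS_n}.
\]
Inner automorphisms act trivially on homology, so $A_n\simeq C(G_n;\R_\chi)$. The shuffle product and block sum make $A$ an algebra in $\cP$. It is commutative because two blocks are interchanged by a permutation matrix. Multiplication by the generator $\sigma\in A_1$ of degree $0$ is the stabilization map. Uncompleted chains $C^o$ give in the same way an algebra $A^o$ in vector spaces.

\begin{proposition}\label{p:bar}
There is a zigzag of quasi-isomorphisms $T(A)_n\simeq C(G_n;\widehat W_\chi)[2n]$. If $F$ has characteristic zero, there is also a zigzag $T(A^o)_n\simeq C^o(G_n;W_\chi)[2n]$, and the two are compatible with completion.
\end{proposition}

\begin{proof}
The weight $n$ part of $A^{\otimes\Sph_p}$ is the sum of the complexes $\bigotimes_{i,j}A_{n_{ij}}$, over all $p\times p$ matrices $(n_{ij})$ of non-negative integers with sum $n$. Given such a matrix, decompose $F^n=\bigoplus E_{ij}$ into coordinate subspaces of dimensions $n_{ij}$. Partial sums of rows and of columns give a pair of flags $y\in(\fF\wedge\fF)_p$. The shuffle product and the inclusion of $L=\prod\GL(E_{ij})$ in the stabilizer of $y$ define a map
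\[
\theta\colon (A^{\otimes\Sph_p})_n\longrightarrow C\bigl(G_n;\widetilde\ell^1((\fF\wedge\fF)_p)_\chi\bigr)_{\fS_n}.
\]
Here $\widetilde\ell^1$ omits the base point. Different choices of the $E_{ij}$ differ by $\fS_n$, so $\theta$ is well defined. It is simplicial because the shuffle product is associative and commutative.

Any two flags are split by a common basis. Hence the matrices $(n_{ij})$ index the $G_n$-orbits of pairs of flags. The stabilizer of $y$ is $L\ltimes U$ with $U$ unipotent. By Eilenberg--Zilber, Shapiro's lemma and the amenability of $U$, the map $\theta$ is a quasi-isomorphism for each $p$. By Eilenberg--Zilber and Lemma~\ref{l:ubc}, the completed reduced chains of $\fF\wedge\fF$ are equivariantly quasi-isomorphic to $\widehat W[2n]$. This proves the first claim.

For ordinary homology we must replace amenability. The central element of $L$ acting on $E_{ij}$ by $4^{i+j}$ acts on $H_q(U;\R)$, $q>0$, as an operator annihilated by a polynomial whose roots are negative powers of $4$. This follows by filtering $U$ with $\Q$-vector spaces as quotients. A central element acts trivially on the homology of $L$, so $H_*(L;H_q(U;\R)_\chi)=0$ for $q>0$. Thus $L\to L\ltimes U$ is again a homology isomorphism.
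\end{proof}

\subsection{Attaching cells}

The next lemma is a characteristic zero form of the cell attachment arguments of \cite{GKRW1}. We include a proof that is valid in both of our categories.

\begin{lemma}\label{l:cells}
Let $f\colon M\to A$ be a map of algebras and $\epsilon\in\{0,1\}$. Suppose that for all $n\ge1$ the complex $T(M)_n$ is $2n$-connective and $\cone(T(f)_n)$ is $(2n+2-\epsilon)$-connective. Then there are $(2n-\epsilon)$-connective complexes $V_n$ of weight $n$, with $V_1=\cone(f_1)$, and an extension of $f$ to a quasi-isomorphism of algebras $M'\to A$, such that the following holds. The algebra $M'$ has a filtration by $M$-submodules, finite in each weight, with associated graded $M\otimes\Sym(\bigoplus_n V_n)$.
\end{lemma}

\begin{proof}
Suppose that $N=M\otimes\Sym(V_{<n})$ has been given a differential and a map $f\colon N\to A$ that is a quasi-isomorphism in weights below $n$. Put $V_n=\cone(N_n\to A_n)=A_n\oplus N_n[1]$. Extend the differential and $f$ to $N\otimes\Sym(V_n)$ by
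\[
d(a,x)=(da+fx,-dx)-x,\qquad f(a,x)=a.
\]
The weight $n$ part is now a mapping cylinder, so $f$ becomes a quasi-isomorphism in weight $n$. Give $M$ filtration degree $0$ and $V_j$ filtration degree $j^2$. The term $-x$ lowers this degree, so the associated graded is as stated.

It remains to estimate the connectivity of $V_n$. Write $\widetilde C$ for reduced simplicial chains. The terms of $T(A)_n$ with a single factor of positive weight form the subcomplex $A_n\otimes\widetilde C(\Sph)$. The quotient involves only lower weights, and the same holds for $N$. Therefore
\[
\cone\bigl(T(N)_n\to T(A)_n\bigr)\simeq V_n\otimes\widetilde C(\Sph)\simeq V_n[2].
\]
By Eilenberg--Zilber, $T(N)/T(M)$ has a filtration whose graded pieces are, up to homotopy, retracts of
\[
T(M)\otimes V_{<n}^{\otimes k}\otimes\widetilde C(\Sph^{\wedge k}),\qquad k\ge1.
\]
In weight $n$ these are $(2n-\epsilon k+2k)$-connective by induction. So the cones of both $T(M)_n\to T(N)_n$ and $T(M)_n\to T(A)_n$ are $(2n+2-\epsilon)$-connective. Hence so is $V_n[2]$.
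\end{proof}

\subsection{Proof of Theorem~\ref{B}}

Take $\chi$ trivial and $M=\R[\sigma]$. Then $T(M)_n=\widetilde C(\Sph^{\wedge n})_{\fS_n}$ is $2n$-connective. On this complex, $\theta$ is induced by the smash square of the map $(S^1)^{\wedge n}\to\fF$ that parametrizes the standard apartment. So the fundamental class maps to $\pm w_\emptyset$ in
\[
H_{2n}(T(A)_n)=H_0^{\ell^1}(G_n;\widehat W).
\]
By Lemma~\ref{l:gen}, $\widehat W$ is a quotient of $\bigoplus_J\ell^1(G_n)$, and $w_\emptyset$ spans this homology group. Thus Lemma~\ref{l:cells} applies with $\epsilon=1$.

The complex $V_1$ is acyclic because $F^\times$ is amenable. For $j\ge2$ the complex $V_j$ has connectivity $2j-1\ge3j/2$. Hence $\Sym(V)$ is $\lceil 3m/2\rceil$-connective in weight $m$. The cone of multiplication by $\sigma$ on $M$ is $\R$, in weight $0$. Using the filtration of $M'$, we conclude that $\cone(A_{m-1}\to A_m)$ is $\lceil 3m/2\rceil$-connective. Apply \eqref{e:cone} with $m=n+1$. \qed

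\section{Uniform acyclicity of flatmate complexes}\label{s:flat}

In this section we prove a version, for $\GL_n$ over arbitrary valued fields, of Monod's flatmate theorem \cite{Mon24}. We then use it to compare $\SL_n(K)$ with $\SL_n(K_\infty)$.

Let $\F$ be a restricted product of valued fields $F_v$ with respect to their valuation rings $O_v$, and put $\OO=\prod O_v$. A \emph{lattice} is a module $g\OO^n$ with $g\in\GL_n(\F)$. The \emph{apartment} of a basis $x_1,\dots,x_n$ of $\F^n$ consists of the lattices $\bigoplus a_i\OO x_i$ with $a_i\in\F^\times$. A tuple of lattices is \emph{flat} if it lies in an apartment. Flat tuples form a simplicial set $\Fl^n$.

\subsection{Filling cycles}

\begin{lemma}\label{l:flat}
Every reduced $p$-cycle $z$ of $\Fl^n$, with integer or real coefficients, bounds a chain of norm at most $c_{n,p}\|z\|$.
\end{lemma}

\begin{proof}
We use induction on $n$, starting from the point $\Fl^0$. Each lattice $L$ has a unique scalar multiple $L^\circ$ with $L^\circ\cap\F e_1=\OO e_1$. Let $\beta$ be barycentric subdivision, where the barycentre of the face $J$ of $(L_0,\dots,L_p)$ is $\bigcap_{j\in J}L_j^\circ$. An apartment containing the $L_j$ contains all barycentres. So the usual homotopy between $\beta$ and the identity consists of flat tuples, and its norm depends only on $p$.

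A simplex of $\beta z$ is a chain $M_0\supseteq\dots\supseteq M_p$ in one apartment, with $M_j\cap\F e_1=\OO e_1$. We claim that the basis of this apartment can be chosen to contain $e_1$. Work at one place, and write $M_j=\bigoplus I_{ji}x_i$ and $e_1=\sum a_ix_i$. As $e_1$ is primitive in $M_0$, there is an $i$ with $I_{0i}=O_va_i$. Since $a_i\in I_{ji}\subseteq I_{0i}$, we have $I_{ji}=O_va_i$ for all $j$. So $x_i$ may be replaced by $e_1$.

Choose $a\in\F^\times$ such that all lattices occurring in $\beta z$ have their first coordinates in $a\OO$. By the claim, the prism homotopy from $\beta z$ to its image under
\[
M\longmapsto M+a\OO e_1=a\OO e_1\oplus\mathrm{pr}(M)
\]
consists of flat tuples. Here $\mathrm{pr}$ forgets the first coordinate. The image is a cycle in a copy of $\Fl^{n-1}$, where the induction hypothesis applies.
\end{proof}

\begin{lemma}\label{l:monomial}
Suppose $g\in\GL_n(\F)$ maps a non-empty family of lattices of the standard apartment into that apartment. Then some monomial matrix with the same determinant as $g$ has the same effect on the family.
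\end{lemma}

\begin{proof}
Work at one place. Keep the entries of $g$ belonging to a term of least valuation in the expansion of $\det g$, and call the resulting monomial matrix $w$. Suppose $d'gd\in\GL_n(O_v)$ with $d,d'$ diagonal. Then $d'wd$ is integral, and its determinant is a term of least valuation in $\det(d'gd)$, hence a unit. So $d'wd\in\GL_n(O_v)$. Finally, correct the determinant of $w$ by a diagonal matrix of units.
\end{proof}

\subsection{Number fields}

We use the following results on continuous bounded cohomology, for $n\ge2$.
\begin{enumerate}[(M1)]
\item The cohomology $\Hcb^*(P)$ of a locally compact second countable group is computed by the invariant $L^\infty$-cochains on any amenable $P$-space, compatibly with restriction to closed subgroups. It is unchanged on dividing by an amenable closed normal subgroup, and restriction to a lattice is injective \cite[\S\S7.5, 8.4--8.6]{Mon01}.
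\item The restriction $\Hcb^q(\SL_n(\mathbb A_K))\to\Hb^q(\SL_n(K))$ is bijective for all $q$ \cite{Mon10}. This is Monod's invariance theorem for irreducible lattices in a product of $\ell$ groups, which holds for $q<2\ell$, applied with $\ell$ arbitrarily large. Irreducibility is strong approximation.
\item The restriction $\Hcb^q(\SL_n(K_\infty))\to\Hb^q(\SL_n(\mathcal O_S))$ is bijective for $q<2|S|(n-1)$ \cite[Theorem D bis]{Mon24}.
\end{enumerate}

\begin{proposition}\label{p:adele}
The restriction $\Hcb^q(\SL_n(K_\infty))\to\Hb^q(\SL_n(K))$ is bijective for all $q$.
\end{proposition}

\begin{proof}
Let $\F$ be the ring of finite adeles. By Lemma~\ref{l:flat}, the total complex of
\[
L^\infty\bigl(\SL_n(K_\infty)^{q+1}\times\Fl^n_p\bigr)
\]
is a resolution of $\R$ with weak-$*$ continuous differentials. The group $\SL_n(\mathbb A_K)$ acts properly on the underlying spaces, so the modules are acyclic and their invariants compute $\Hcb^*(\SL_n(\mathbb A_K))$.

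Fix $q$ and put $E=L^\infty(\SL_n(K_\infty)^{q+1})^{\SL_n(K_\infty)}$. Let $\mathcal A$ be the standard apartment and $N\subseteq\SL_n(\F)$ the monomial group. The group $\SL_n(\F)$ is transitive on apartments, so by Lemma~\ref{l:monomial} the invariants are $\ell^\infty(\mathcal A^{p+1};E)^N$. The group $N$ is abelian-by-compact, so $\mathcal A$ has an $N$-invariant mean. Averaging in one variable shows that the cohomology in $p$ is $E$, in degree zero. Hence inflation from $\SL_n(K_\infty)$ to $\SL_n(\mathbb A_K)$ is an isomorphism. Now use (M2).
\end{proof}

\section{Finite-dimensionality}\label{s:finite}

In this section we prove Theorem~\ref{E}. We show that, modulo coboundaries and a small error, a Lipschitz cocycle is controlled by its values on a compact set. The statement is first proved in exact form over an ultrapower.

Let $G=\GL_n(K_\infty)$ and let $H$ be its identity component, so that $\Hcb^*(H)=\Hcb^*(\SL_n(K_\infty))$. Give $G$ a left-invariant Riemannian metric, with distance $\infty$ between components. Give $G^{p+1}$ the sum metric and $Y_p=H\backslash G^{p+1}$ the quotient metric.

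\emph{Lipschitz} functions are understood to be bounded, and $\|f\|_L$ is the maximum of the supremum norm and the Lipschitz constant. Right convolution in each variable with a smooth compactly supported probability density turns $L^\infty$-cochains into Lipschitz cochains. This operator and its standard homotopy to the identity commute with left translations, and the homotopy preserves Lipschitz cochains. So in (M1) we may use Lipschitz cochains whenever a group acts by left translations on finitely many copies of $G$.

Put $B_r=\{g:\|g\|,\|g^{-1}\|\le r\}$. A tuple $(g_0,\dots,g_p)$ is \emph{$r$-small} if $g_i^{-1}g_j\in B_r$ for all $i,j$. It is \emph{$r$-flat} if $g_i\in gd_iB_r$ for some $g\in G$ and some diagonal matrices $d_i$. The $r$-small tuples form a compact subset of $Y_p$.

\subsection{An exact complex over the ultrapower}

Fix a non-principal ultrafilter on $\mathbb N$. We denote ultrapowers by a star, and take limits along the ultrafilter. Let $\F=K_\infty^*$, let $\OO$ be the subring of classes of bounded sequences, and let $\st\colon\OO\to K_\infty$ be the limit map. Then $\F$ is a finite product of valued fields. The group $\Lambda=\F^\times/\OO^\times$ is a quotient of the divisible group of elements that are positive real at each place, and the kernel is divisible. We may therefore choose a homomorphic section $\lambda\mapsto t^\lambda$ with positive values. For $\lambda\in\Lambda^n$, we write $t^\lambda$ for the corresponding diagonal matrix.

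Call a tuple in $G^*=\GL_n(\F)$ \emph{flat} if the lattices $g_i\OO^n$ form a flat tuple, and \emph{small} if they coincide. Equivalently, it is represented by a sequence of $r$-flat, respectively $r$-small, tuples for a fixed $r$. The set $Y_p^*$ carries the limit distance, with values in $[0,\infty]$. Points at finite distance from a small tuple are small.

Let $\widetilde\cD^p$ be the Banach space of all Lipschitz functions on the flat part of $Y^*_p$. Let $\cD^p$ be the subspace of functions vanishing on small tuples.

\begin{proposition}\label{p:exact}
The cochain complex $\cD^\bullet$ is exact.
\end{proposition}

\begin{proof}
Restriction to small tuples maps $\widetilde\cD$ onto the complex of $H$-invariant Lipschitz cochains on $G$. We show that this map is a quasi-isomorphism.

\emph{Step A: coordinates.} Every flat tuple is $H^*$-equivalent to one of the form $(t^{\lambda_i}h_i)_i$ with $h_i\in\GL_n(\OO)$. The value of a Lipschitz function depends only on the pairs $(\lambda_i,\st\,h_i)\in\Lambda^n\times G$. Call $\Omega=\{\lambda_0,\dots,\lambda_p\}$ the \emph{support} of the tuple. The elements $x\in H^*$ fixing the lattices $t^\lambda\OO^n$, $\lambda\in\Omega$, act on $\Omega\times G$ by
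\[
(\lambda,h)\longmapsto\bigl(\lambda,\st(t^{-\lambda}xt^\lambda)h\bigr).
\]
They act through a subgroup $P_\Omega\subseteq G^\Omega$, which we describe at one place.

Let $m_{ab}$ be the maximum of $\lambda^a-\lambda^b$ over $\lambda\in\Omega$, where superscripts denote coordinates. The entry $x_{ab}$ has valuation at least $m_{ab}$. Its coefficient at $t^{m_{ab}}$ is the $(a,b)$-entry of $\st(t^{-\lambda}xt^\lambda)$ when $\lambda$ attains the maximum, and that entry is zero otherwise. For fixed $\lambda$, attaining the maximum is a preorder on the indices. Its equivalence classes are the blocks of the partition $\pi(\Omega)$, in which $a\sim b$ if $\lambda^a-\lambda^b$ is constant on $\Omega$. Consequently
\[
P_\Omega=L_{\pi(\Omega)}\ltimes U_\Omega .
\]
Here $L_\pi\subseteq H$ is the block diagonal group for a family $\pi$ of partitions, one at each place, embedded diagonally in $G^\Omega$. The group $U_\Omega$ is unipotent algebraic. For given $|\Omega|$, only finitely many groups $P_\Omega$ occur, up to relabelling $\Omega$.

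Let $D^p$ consist of the functions on $(\Lambda^n\times G)^{p+1}$ that are uniformly bounded and Lipschitz in the $G$-variables, invariant under simultaneous translation of the $\lambda_i$, and $P_\Omega$-invariant on tuples with support $\Omega$. By Lemma~\ref{l:monomial}, $\widetilde\cD$ is the subcomplex of $D$ invariant under the finite group of signed permutation matrices in $H$. Taking invariants under a finite group is exact. So it suffices to show that restricting $D$ to $\lambda_0=\dots=\lambda_p=0$ is a quasi-isomorphism.

\emph{Step B: the unipotent radicals.} Define $D'\supseteq D$ by requiring only $L_{\pi(\Omega)}$-invariance. We claim that $D\to D'$ is a quasi-isomorphism.

Fix $\Omega$. For $\emptyset\ne\Omega'\subseteq\Omega$ and $Q=P_\Omega$ or $L_{\pi(\Omega)}$, let $E(\Omega',Q)$ be the complex of $Q$-invariant Lipschitz cochains on $\Omega'\times G$. Each projection $P_\Omega\to G$ has closed image and nilpotent kernel, so these actions are amenable. By (M1), $E(\Omega',P_\Omega)\to E(\Omega',L_{\pi(\Omega)})$ induces the restriction $\Hcb^*(P_\Omega)\to\Hcb^*(L_{\pi(\Omega)})$, which is an isomorphism.

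Let $E^\circ(Q)\subseteq E(\Omega,Q)$ consist of the cochains that vanish on tuples with support smaller than $\Omega$. Inclusion--exclusion gives an exact sequence
\[
0\to E^\circ(Q)\to E(\Omega,Q)\to\bigoplus_{|\Omega'|=|\Omega|-1}E(\Omega',Q)\to\dots\to\bigoplus_{|\Omega'|=1}E(\Omega',Q)\to0.
\]
Hence $E^\circ(P_\Omega)\to E^\circ(L_{\pi(\Omega)})$ is a quasi-isomorphism.

Now filter $D$ and $D'$ by the cardinality of the support. The filtration is finite in each degree. A graded piece consists of the bounded families of elements of the complexes $E^\circ$, indexed by the sets $\Omega$ of given cardinality modulo translation. Only finitely many different complexes occur. By the open mapping theorem, the complex of bounded families in an exact Banach complex is exact. Applied to the mapping cones, this proves the claim.

\emph{Step C: the translations.} The complex $D'$ is the diagonal of the bicosimplicial space of functions $f(\lambda_0,\dots,\lambda_p;h_0,\dots,h_q)$ satisfying the same conditions. By Eilenberg--Zilber, we may fix $q$ and compute the cohomology in $p$.

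Let $E_\pi$ be the space of $L_\pi$-invariant Lipschitz functions on $G^{q+1}$. Let $Z_\pi$ be the nerve of the group of vectors in $\Lambda^n$ that are constant on the blocks of $\pi$. Filter by the total number of blocks of $\pi(\Omega)$. The graded pieces are sums of the complexes of bounded $E_\pi$-valued cochains of the pairs
\[
\Bigl(Z_\pi,\ \bigcup_{\pi'\text{ strictly coarser than }\pi}Z_{\pi'}\Bigr).
\]
An invariant mean, applied pointwise, shows that the bounded $E_\pi$-valued cohomology of each $Z_{\pi'}$ is $E_\pi$, in degree zero. The family of all $Z_{\pi'}$ is closed under intersection. So by Mayer--Vietoris the same holds for every non-empty union of them. Therefore only the coarsest $\pi$ contributes. For it $L_\pi=H$, and the contribution is the space of $H$-invariant Lipschitz functions on $G^{q+1}$, in degree $p=0$. This completes the proof.
\end{proof}

\subsection{Uniform estimates}

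A finite chain on $G$, or on $Y_\bullet$, has \emph{complexity at most $N$} if it is a combination of at most $N$ tuples, each $N$-flat, with coefficients in $[-N,N]$. A linear map on the $p$-chains is \emph{controlled} if its values on single tuples have bounded complexity.

\begin{lemma}\label{l:phi}
There is an $H$-equivariant chain map $\Phi$ of $\Z[G^{\bullet+1}]$ that is the identity in degree $0$ and is controlled in each degree. It is homotopic to the identity through an equivariant homotopy $\kappa$ that is $\ell^1$-bounded in each degree. If $G=\GL_n(\C)$, then $\Phi$ can be chosen to preserve the chains on $\GL_{n-1}(\C)$.
\end{lemma}

\begin{proof}
The flat tuples in $G^*$ form an acyclic complex. Indeed, after choosing a representative $g$ for each lattice $g\OO^n$, a prism homotopy reduces this to Lemma~\ref{l:flat}.

Suppose $\Phi$ is defined below degree $p$. We claim that the cycles $\Phi\partial x$, for $x\in G^{p+1}$, have fillings of bounded complexity. Otherwise choose $x_i$ such that $\Phi\partial x_i$ has no filling of complexity at most $i$. These cycles have bounded complexity and integer coefficients, so they define a finite cycle of flat tuples in $G^*$. A filling of that cycle gives fillings of bounded complexity for almost all $i$, a contradiction.

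Choose such fillings on representatives of the free $H$-orbits. Define $\kappa(x)$ inductively as the cone on $x-\Phi x-\kappa\partial x$ with apex the first entry of $x$. For the last assertion, first construct $\Phi$ for $\GL_{n-1}(\C)$. Extend it equivariantly to the tuples contained in one left coset of this subgroup, and treat the other tuples as above.
\end{proof}

For a finite chain $z$ on $Y_p$, let $|z|_r$ be the supremum of $f(z)$ over all $f$ with $\|f\|_L\le1$ that vanish on $r$-small tuples. This seminorm decreases with $r$. For a finite chain $z$ on the flat part of $Y_p^*$, let $|z|_*$ be the supremum of $f(z)$ over the unit ball of $\cD^p$.

\begin{lemma}\label{l:seminorms}
Let $z$ be a finite chain on the flat part of $Y_p^*$.
\begin{enumerate}[(i)]
\item Write $z=\sum_ja_jy^j$, and let $z_i=\sum_ja_{j,i}y^j_i$, where $(y^j_i)_i$ represents $y^j$ and $\lim_i a_{j,i}=a_j$. Then $\lim_i|z_i|_i\le|z|_*\le\lim_i|z_i|_r$ for every $r\ge1$.
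\item There is a constant $c_p$, independent of $z$, with $\inf_w|z-\partial w|_*\le c_p|\partial z|_*$. Here $w$ runs over the finite chains of flat tuples.
\end{enumerate}
\end{lemma}

\begin{proof}
For the first inequality in (i), take the limit of almost optimal test functions. For the second, let $f$ be in the unit ball of $\cD^p$. Define $f_i$ by truncating to $[-1,1]$ the function
\[
x\longmapsto\min\Bigl\{\min_j\bigl(f(y^j)+d(x,y_i^j)\bigr),\ d(x,\{r\text{-small tuples}\})\Bigr\}.
\]
If $f(y^j)\ne0$, then $y^j$ is not small, so the distance from $y_i^j$ to the $r$-small tuples tends to infinity. It follows that $f_i$ is an admissible test function for almost all $i$, and that $\lim f_i(y_i^j)=f(y^j)$.

By the Hahn--Banach theorem, the infimum in (ii) equals $\varphi(z)$ for a linear functional $\varphi$ that is dominated by $|\cdot|_*$ and vanishes on boundaries. As a function on tuples, $\varphi$ is a cocycle in the unit ball of $\cD^p$. Proposition~\ref{p:exact} and the open mapping theorem give $\varphi=\psi\circ\partial$ with $\psi\in\cD^{p-1}$ and $\|\psi\|_L\le c_p$.
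\end{proof}

\begin{lemma}\label{l:approx}
For all $p$ and $\varepsilon>0$ there are $r\ge1$ and controlled maps $h_{p-1},h_p$ on the chains of $Y_\bullet$, raising degrees by one, such that
\[
|\Phi y-\partial h_py-h_{p-1}\partial y|_r\le\varepsilon\qquad\text{for all }y\in Y_p.
\]
\end{lemma}

\begin{proof}
For $p=0$ take zero maps, since every $0$-tuple is $1$-small. For $p\ge1$ choose $\varepsilon'>0$ with $c_p(p+1)\varepsilon'<\varepsilon$. Take $r',h_{p-2},h_{p-1}$ from the statement for $p-1$ and $\varepsilon'$. The chains $z(y)=\Phi y-h_{p-1}\partial y$ have bounded complexity. Summing the inequality over the faces of $y$ gives $|\partial z(y)|_{r'}\le(p+1)\varepsilon'$.

We need an $N$ such that every $y$ admits a chain $w$ of complexity at most $N$ with $|z(y)-\partial w|_N\le\varepsilon$. Suppose that $y_i$ is a counterexample for $N=i$. The chains $z(y_i)$ define a finite chain $z$ on the flat part of $Y_p^*$, and $|\partial z|_*\le(p+1)\varepsilon'$ by Lemma~\ref{l:seminorms}(i). By part (ii) there is a $w$ with $|z-\partial w|_*<\varepsilon$. Represent $w$ by chains $w_i$ of bounded complexity. By part (i), $|z(y_i)-\partial w_i|_i<\varepsilon$ for almost all $i$, which is a contradiction. Set $r=N$ and $h_py=w$.
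\end{proof}

\subsection{Proof of Theorem~\ref{E}}

Fix $q\ge1$ and $\varepsilon>0$, and take $r,h_{q-1},h_q$ from Lemma~\ref{l:approx}. Let $c$ be a cocycle on $Y_q$ with $\|c\|_L\le1$ and with $|c|\le\delta$ on $r$-small tuples. The function $\sgn(c)\max(|c|-\delta,0)$ is a test function for $|\cdot|_r$ and is $\delta$-close to $c$. Evaluating $c$ on the chain in Lemma~\ref{l:approx}, and using the homotopy $\kappa$, we find
\begin{equation}\label{e:est}
\|c-db\|_\infty\le\varepsilon+c'\delta,\qquad\|b\|_\infty\le c',\qquad\text{where }b=c\circ(h_{q-1}+\kappa).
\end{equation}
The constant $c'$ depends on $\varepsilon$ but not on $c$ or $\delta$. The cochain $b$ need not be measurable, but we shall only use its restriction to $\Gamma=\SL_n(K)$.

By Proposition~\ref{p:adele} and the open mapping theorem, there is a constant $c_0$ with the following property. Every bounded $q$-cocycle $f$ on $\Gamma$ has the form $c|_\Gamma+db_0$, where $c$ is a Lipschitz cocycle and $\|c\|_L+\|b_0\|_\infty\le c_0\|f\|_\infty$. Choose $\varepsilon$, and then $\delta$, with $2c_0(\varepsilon+c'\delta)\le1/2$.

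By Arzel\`a--Ascoli, the unit ball of Lipschitz cocycles contains a finite set that is $\delta$-dense in it for the supremum norm on $r$-small tuples. Let $E$ be the span of the restrictions of this set to $\Gamma$. Apply \eqref{e:est} to half the difference between a cocycle in the unit ball and a nearby element of the finite set. We obtain for every $f$ a decomposition
\[
f=e+db+f',\qquad e\in E,\quad \|e\|_\infty+\|b\|_\infty\le c''\|f\|_\infty,\quad\|f'\|_\infty\le\tfrac12\|f\|_\infty,
\]
with $c''$ independent of $f$. Repeat with the cocycle $f'$ and sum the geometric series. This shows that the finite-dimensional space $E$ surjects onto $\Hb^q(\Gamma)$. \qed

\section{Slope two for number fields}\label{s:two}

In this section $G_n=\GL_n(K)$. We transfer stability from ordinary homology to $\ell^1$-homology, and then show that the resulting range is sharp. Let $\chi\colon K^\times\to\{\pm1\}$ be the product of the signs at an even number of real places, possibly none.

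\subsection{Comparison with ordinary homology}

By Borel--Yang \cite{BY}, $H^*(\SL_m(K);\R)$ is the continuous cohomology of $\SL_m(K_\infty)$. This is a tensor product over the archimedean places, with the following factors \cite{Bor}. A complex place contributes an exterior algebra on the Borel classes $x_{2i-1}$, $2\le i\le m$. A real place contributes the exterior algebra on the restrictions of those $x_{2i-1}$ with $i$ odd, together with an Euler class of degree $m$ and square zero if $m$ is even. Restriction to $\SL_{m-1}$ kills $x_{2m-1}$ and preserves the other Borel classes. Conjugation by $g\in G_m$ fixes the Borel classes and multiplies each Euler class by the sign of $\det g$ at its place.

\begin{lemma}\label{l:BY}
We have $H_q(G_m,G_{m-1};\R_\chi)=0$ for $q\le2m-2$.
\end{lemma}

\begin{proof}
This is clear for $m=1$. For $m\ge2$, the Hochschild--Serre spectral sequence of the determinant reduces us to the $\chi$-isotypic part of the cohomology of $(\SL_m(K),\SL_{m-1}(K))$. If $\chi$ is trivial, restriction is onto on this part, and its kernel starts in degree at least $2m-1$. Otherwise the $\chi$-part of $H^*(\SL_j(K);\R)$ consists of multiples of a product of at least two Euler classes. It therefore vanishes below degree $2j$. Use this for $j=m-1$ and $j=m$.
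\end{proof}

\begin{proposition}\label{p:two}
The cone of $C(G_{m-1};\R_\chi)\to C(G_m;\R_\chi)$ is $(2m-1)$-connective.
\end{proposition}

\begin{proof}
The space $\Hb^q(G_n;\R_\chi)$ injects into $\Hb^q(\SL_n(K))$, because the quotient $K^\times$ is amenable. By Theorem~\ref{E} and Lemma~\ref{l:proj}(ii), each $A_n$ is homotopy equivalent to its homology, which is finite-dimensional in each degree. This has two consequences. First, $T(A)_n$ has the same homology whether it is formed with algebraic or with completed tensor products. Second, $H_*^{\ell^1}(G_n;\widehat W_\chi)$ is finite-dimensional in each degree, by Proposition~\ref{p:bar}.

Let $P=\bigoplus_J\R[G_n]\to W_\chi$ be the surjection defined by the elements $w_J$, and let $N$ be its kernel. By the norm bound in Lemma~\ref{l:gen}, the completions form an exact sequence $0\to\widehat N\to\widehat P\to\widehat W_\chi\to0$. We obtain a map of exact sequences, in which the group $G_n$ is omitted:
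\[
\begin{array}{ccccccccc}
0\to&H_1(W_\chi)&\to&H_0(N)&\to&H_0(P)&\to&H_0(W_\chi)&\to0\\
&\downarrow&&\downarrow&&\downarrow&&\downarrow\\
0\to&H_1^{\ell^1}(\widehat W_\chi)&\to&H_0^{\ell^1}(\widehat N)&\to&H_0^{\ell^1}(\widehat P)&\to&H_0^{\ell^1}(\widehat W_\chi)&\to0.
\end{array}
\]
The third vertical map is an isomorphism of finite-dimensional spaces. So $H_0^{\ell^1}(\widehat N)$ is finite-dimensional. Being the cokernel of a bounded operator between Banach spaces, it is then Hausdorff. The second vertical map has dense image and is therefore onto. A diagram chase shows that the first vertical map is onto and the fourth is bijective.

By Proposition~\ref{p:bar}, the cone of $T(A^o)_n\to T(A)_n$ is thus $(2n+2)$-connective. Apply Lemma~\ref{l:cells} to $A^o\to A$, in vector spaces and with $\epsilon=0$. Up to quasi-isomorphism, the cone of $\sigma$ on $A$ is then filtered with associated graded
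\[
\cone(\sigma\colon A^o\to A^o)\otimes\Sym(V).
\]
The first factor is $(2a-1)$-connective in weight $a$ by Lemma~\ref{l:BY}. The second is $2b$-connective in weight $b$. The proposition follows.
\end{proof}

\subsection{Proof of Theorem~\ref{C}(i) and (ii)}

The case $R=K$ follows from Proposition~\ref{p:two} and \eqref{e:cone}. For the other cases put $\mathcal H^q_n=\Hcb^q(\SL_n(K_\infty))=\Hb^q(\SL_n(K))$. Conjugation by $\mathrm{diag}(a,1,\dots,1)$ defines an action of $K^\times$ on $\mathcal H_n^q$, which depends only on the signs of $a$ at the real places.

Recall that if $\Gamma'$ is normal in $\Gamma$ with abelian quotient and $\Hb^q(\Gamma')$ is finite-dimensional, then $\Hb^q(\Gamma)$ is the space of invariants in $\Hb^q(\Gamma')$. The same holds for sign coefficients and isotypic parts. Indeed, restriction is injective. A cocycle representing an invariant class differs from its translates by coboundaries with uniformly bounded primitives, by the open mapping theorem, so it can be averaged.

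Consequently the $\chi$-part of $\mathcal H^q_n$ is $\Hb^q(G_n;\R_\chi)$. A character of the sign group that is trivial on $\mathcal O_S^\times$ satisfies $\chi(-1)=1$. So Proposition~\ref{p:two} shows that
\[
(\mathcal H^q_{n+1})^{\mathcal O_S^\times}\longrightarrow(\mathcal H^q_n)^{\mathcal O_S^\times}
\]
is bijective for $q\le2n-1$ and injective for $q\le2n$.

By (M3), the source is $\Hb^q(\GL_{n+1}(\mathcal O_S))$ for $q<2|S|n$. The target is $\Hb^q(\GL_n(\mathcal O_S))$ for $q<2|S|(n-1)$, and for all $q$ if $n=1$. In every degree the target injects into $\Hb^q(\SL_n(\mathcal O_S))$, since this group contains the lattice $\SL_n(\mathcal O_K)$. Inserting $|S|\ge2$ and $|S|=1$ gives the stated ranges. \qed

\subsection{Sharpness}

Let $m\ge2$ and $k=2m-1$. For smooth functions on $\C P^{m-1}$ define
\[
I(f_1,\dots,f_k)=\int_{\C P^{m-1}}f_1\,df_2\wedge\dots\wedge df_k .
\]
This form is alternating by Stokes' theorem. For $g_i\in\GL_m(\C)$ let $Q_i(z)=|g_i^{-1}z|^2$. Following Goncharov \cite{Gon}, put
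\[
\psi(g_0,\dots,g_k)=I\bigl(\log(Q_1/Q_0),\dots,\log(Q_k/Q_0)\bigr).
\]
This is a smooth invariant cocycle. It vanishes on tuples in $\GL_{m-1}(\C)$, since for these all the functions are invariant under rotation of the last coordinate.

Up to a non-zero factor, the van Est image of $\psi$ is the invariant form that evaluates $I$ on the functions $X(z)/|z|^2$, for Hermitian forms $X$. It vanishes when an argument is scalar. It is not zero: the functions $z_j\bar z_1/|z|^2$ map $\C P^{m-1}$ with degree $\pm1$ onto a sphere in $\R\times\C^{m-1}$, and $I$ computes the enclosed volume. So $\psi$ defines a non-zero class on $\SL_m(\C)$ that vanishes on $\SL_{m-1}(\C)$. This class is a non-zero multiple of $x_{2m-1}$.

\begin{lemma}\label{l:bounded}
For each $r$, the cocycle $\psi$ is bounded on $r$-flat tuples.
\end{lemma}

\begin{proof}
By invariance we may assume that each $Q_i$ is within a factor $r^2$ of a diagonal form $\bar Q_i$. Put $f_i=\log(Q_i/Q_0)$ and $\bar f_i=\log(\bar Q_i/\bar Q_0)$. Then $|f_i-\bar f_i|\le4\log r$. The functions $\bar f_i$ are invariant under the compact torus, so $I(\bar f_1,\dots,\bar f_k)=0$. Replace $\bar f_i$ by $f_i$ one index at a time, and move the difference into the first slot of $I$. It then suffices to bound the total mass of a wedge product of $2m-2$ forms $d\log Q$, where each $Q=\sum q_{ab}z_a\bar z_b$ is one of the $Q_i$ or $\bar Q_i$.

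Use coordinates $z_a=\exp(u_a+i\vartheta_a)$ with $z_m=1$. Then
\[
d\log Q=\sum_{a,b}\frac{q_{ab}z_a\bar z_b}{Q}\bigl(du_a+du_b+i(d\vartheta_a-d\vartheta_b)\bigr).
\]
Comparison with the diagonal form shows that the coefficient indexed by $(a,b)$ has absolute value at most $r^4\exp(-|u_a-u_b-\gamma_{ab}|)$, for real constants $\gamma_{ab}$ depending on $Q$. A non-zero term of the wedge product contains $m-1$ factors $d\vartheta_a-d\vartheta_b$, whose indices form a spanning tree. The product of the corresponding exponentials has integral $2^{m-1}$ over $u\in\R^{m-1}$. The remaining coefficients are bounded, so the mass is bounded in terms of $m$ and $r$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}(iii)]
Let $m=n+1$, and take $\Phi$ for $\GL_m(\C)$ as in Lemma~\ref{l:phi}. By Lemma~\ref{l:bounded}, $\psi\circ\Phi$ is a bounded cocycle on the discrete group $\GL_m(\C)$. It vanishes identically on $\GL_{m-1}(\C)$, and it is cohomologous to $\psi$ as an ordinary cocycle.

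Pull it back along an embedding $K\to\C$, chosen to be non-real if possible. If the embedding is non-real or $m$ is odd, the resulting class in $H^{2m-1}(\SL_m(K);\R)$ is non-zero by the theorem of Borel--Yang. So its bounded class is non-zero. By Proposition~\ref{p:adele} and (M1), it stays non-zero on the lattice $\SL_m(\mathcal O_K)$. It therefore defines a non-zero element of the kernel of $\rho_n^{2n+1}$ for each of the rings $R$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{D}]
Let $K=\Q$ or $\Q(i)$. The space $\Hcb^q(\GL_n(K_\infty))$ consists of the invariants of the sign group in $\mathcal H_n^q$. It is therefore identified with $\Hb^q(\GL_n(K))$, compatibly with stabilization. Apply Theorem~\ref{C}.
\end{proof}

\end{document}
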